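\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,framed}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\def\R{\mathbb R}
\def\del{\partial}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\area{\operatorname{area}}
\renewcommand\phi{\varphi}

\title{Absolutely Periodic Billiard Orbits and the Remainder in Weyl's Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every bounded planar domain with $C^\infty$ boundary, the two-term Weyl law holds with remainder $O(\lambda^{1/2}(\log\log\log\lambda)^{-c})$, where $c>0$ is an absolute constant. Nothing is assumed about the billiard dynamics or about the growth of the derivatives of the boundary. We also prove the planar case of the Safarov--Vassiliev conjecture: there are no absolutely periodic orbits, and the order of absolute periodicity is bounded in terms of the period alone. Both results come from a quantitative form of Ivrii's conjecture. We obtain it from the recently proved qualitative form, by combining real algebraic geometry with a regularity theorem for mirrors.
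\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, and let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $-\Delta$ in $\Omega$ with Dirichlet or Neumann conditions. We write the counting function $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$ as
$$
N(\lambda)=\frac{\area(\Omega)}{4\pi}\,\lambda\mp\frac{\mathcal L(\del\Omega)}{4\pi}\,\lambda^{1/2}+\mathcal E(\lambda),
$$
where $\mathcal L$ denotes length and the upper sign is for Dirichlet conditions. The following goes back to \cite{Weyl}.

\begin{conjecture}[\textbf{Weyl's Conjecture}]
$\mathcal E(\lambda)=o(\lambda^{1/2})$.
\end{conjecture}

Ivrii \cite{Ivrii} proved this for domains whose periodic billiard trajectories form a null set (see also \cite{Melrose1}), and conjectured that every Euclidean domain has this property. For a long time his conjecture was known only for small periods \cite{Rychlik,GK} and for special classes of domains, such as convex analytic ones (see \cite{SV}). In the plane it was settled in a preprint of December 2026.

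\begin{theoremA}[\textbf{Ivrii's Conjecture in the plane}, \cite{Plane}]
In a bounded planar domain with $C^\infty$ boundary, the set of periodic billiard trajectories has measure zero.
\end{theoremA}

Thus Weyl's conjecture holds in the plane, and one is led to the next problem.

\begin{question}
Is there a rate of decay of $\mathcal E(\lambda)/\lambda^{1/2}$ that is valid for all smooth domains, or can the decay be arbitrarily slow?
\end{question}

Rates are known when variables separate, as in the disc \cite{CdV}, or when one \emph{assumes} a bound on the measure of almost periodic trajectories (see \cite{Ivrii100}, and \cite{Volovoy} for closed manifolds). The statement of Theorem A contains no such bound.

Almost periodic trajectories are most abundant near degenerate periodic ones. Let $f$ be the billiard map. We call a $q$-periodic point $x_0$ \textbf{absolutely periodic of order $n$} if all partial derivatives of $f^q-\mathrm{id}$ up to order $n$ vanish at $x_0$, and \textbf{absolutely periodic} if this holds for every $n$. In \cite{SV} one finds:

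\begin{conjecture}[\textbf{Safarov--Vassiliev}]
A Euclidean billiard has no absolutely periodic orbit.
\end{conjecture}

Callis \cite{Callis} showed that for each $n$, a $C^\infty$-dense set of strictly convex domains has an absolutely periodic orbit of order $n$, and proposed this as a step toward a counterexample. It also suggests that $\mathcal E(\lambda)/\lambda^{1/2}$ might decay arbitrarily slowly. We show that neither of these things happens in the plane.

\begin{theorem}\label{thm_weyl}
There is an absolute constant $c>0$ such that for every bounded planar domain with $C^\infty$ boundary, with Dirichlet or Neumann conditions,
$$
\mathcal E(\lambda)=O\Big(\frac{\lambda^{1/2}}{(\log\log\log\lambda)^{c}}\Big).
$$
\end{theorem}

\begin{theorem}\label{thm_order}
There is an absolute constant $C$ such that no $q$-periodic orbit of a planar billiard with $C^\infty$ boundary is absolutely periodic of order $n\geq\exp\exp(q^C)$. In particular the Safarov--Vassiliev conjecture holds in the plane, and the periodic points of $f$ lie on countably many smooth curves.
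\end{theorem}

By \cite{Callis} the bound must depend on $q$, and the disc shows that curves of periodic points do occur. The dynamical content of Theorem \ref{thm_weyl} is the following statement about the billiard flow $\Phi^t$ on $\overline\Omega\times S^1$.

\begin{theorem}\label{thm_measure}
There is an absolute constant $C$ with the following property. Let $\Omega$ be a bounded planar domain with $C^4$ boundary, let $T\ge T_0(\Omega)$, and put $\eps_T=1/\exp\exp\exp(T^C)$. Then the set of $\zeta$ such that $\dist(\Phi^t\zeta,\zeta)\le\eps_T$ for some $t$ with $1/T\le|t|\le T$ has Liouville measure at most $1/T$.
\end{theorem}

All three theorems depend on Theorem A. We use only its statement, and only once, in Section \ref{sec_perfect}.

\begin{center}
\textbf{Working with finitely many derivatives}
\end{center}

The usual way to study a set of periodic orbits of positive measure is to differentiate the identity $f^q=\mathrm{id}$ many times and pass to an analytic Pfaffian system, as in \cite{GK}. The number of derivatives needed grows with $q$. Since the derivatives of a smooth boundary may grow arbitrarily fast, this cannot give a rate common to all domains. The main difficulties are therefore the following.
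\begin{itemize}
\item Starting from four derivatives, we must show that almost periodicity itself forces the boundary to be smoother, on the part where it is hit.
\item Two reflection points may be conjugate along the whole family of orbits. The irregularities of one mirror might then cancel those of the other.
\item An approximate solution on a measurable set must be turned into an exact analytic one, with effective bounds.
\end{itemize}
For the first point we eliminate all mirrors but one by finite differences. This follows Abel's method for functional equations and the regularity theory in \cite{Jarai,MZ}, and it uses a self-correction argument from \cite{RS}. For the second we show that a mirror which is imaged sharply by other mirrors is determined by them, unless they form an absolute instrument in the sense of Maxwell (see \cite{BW}). For the third we descend through semialgebraic sets of jets.

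\section{Chains of Mirrors and their Jets}\label{sec_chains}

A \textbf{mirror} is an arc $\gamma(s)$, parameterized by arc length and reflecting on its left side, with tangent angle $\theta(s)$ and curvature $\kappa=\theta'$. A \textbf{chain} is a sequence of mirrors $\gamma_0,\dots,\gamma_q$, together with an open family of broken lines which meet them in order at points $\gamma_k(s_k)$ and obey the law of reflection. We do not require that the mirrors bound a domain. We write $\phi_k\in(0,\pi)$ for the angle of reflection, $\beta_k=\sin\phi_k$, and
$$
\gamma_{k+1}(s_{k+1})-\gamma_k(s_k)=l_ke^{i\alpha_k},\qquad l_k>0,\qquad \alpha_k=\theta_k+\phi_k=\theta_{k+1}-\phi_{k+1}.
$$
All of these are functions of $x=(x_1,x_2)=(s_0,\phi_0)$. Put $z_k=\beta_k\,ds_k$ and $a_k=d\alpha_k$. Differentiating, we get
\begin{equation}\label{eq_structure}
\begin{gathered}
z_{k+1}=l_ka_k-z_k,\qquad a_k+a_{k-1}=2\kappa_k\,ds_k,\qquad d\phi_k=a_k-\kappa_k\,ds_k,\\
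dl_k=z_{k+1}\cot\phi_{k+1}-z_k\cot\phi_k,\qquad d\kappa_k^{(r)}=\kappa_k^{(r+1)}ds_k .
\end{gathered}
\end{equation}
The area form $\omega=z_k\wedge a_k=\beta_k\,ds_k\wedge d\phi_k$ does not depend on $k$. We define $J_{ij}$ by $z_i\wedge z_j=J_{ij}\,\omega$. Then $\del s_j/\del\phi_i=J_{ij}/\beta_j$ at fixed $s_i$, and $J_{k,k+1}=l_k$.

We now treat these equations formally. Let $w_k=\tan(\phi_k/2)$, and let $\mathcal R$ be the ring of rational functions of the variables $w_k$, $l_k$, $\kappa_k^{(r)}$ whose denominators are products of the $w_k$ and $1+w_k^2$. Any finite list of values with $w_k,l_k>0$ is realized by some chain, so identities that hold for all chains hold in $\mathcal R$. By \eqref{eq_structure}, for each $k$ the operators $\del/\del s_k$ and $\del/\del\phi_k$ are commuting derivations of $\mathcal R$. They are combinations of $\del_a=\del/\del x_a$, $a=1,2$, with coefficients that contain no derivatives of the curvatures.

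For $m=(m_0,\dots,m_q)$ with all $m_k\ge1$, the \textbf{jet space} $X_m$ has coordinates $w_k>0$, $l_k>0$ and $\kappa_k^{(r)}$, $r\le m_k$. We call $\kappa_k^{(m_k)}$ the \textbf{top coordinate} of mirror $k$. Let $\pi$ be the projection that forgets all top coordinates, and let $V_a(y)=\del_a(\pi y)$, which is a rational map on $X_m$. The \textbf{periodic locus} $P_m\subset X_m$ is given by
$$
w_q=w_0,\qquad z_q=z_0,\qquad a_q=a_0 ,
$$
where the forms are expanded in $dx_1,dx_2$.

A nonempty connected semialgebraic analytic submanifold $W$ of $X_m$, contained in $P_m$, is \textbf{admissible} if $V_1(y),V_2(y)\in\pi(T_yW)$ for all $y\in W$. This implies:
\begin{equation}\label{eq_closure}
\text{if $F\in\mathcal R$ is a function of $\pi y$ and $F=0$ on $W$, then $\del_aF=0$ on $W$.}
\end{equation}
Mirrors $i\ne j$ are \textbf{conjugate on $W$} if $J_{ij}\equiv0$ on $W$. Mirror $k$ is \textbf{isolated on $W$} if some function $F\in\mathcal R$ on $X_m$ vanishes on $W$ and satisfies, on $W$,
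$$
\frac{\del F}{\del\kappa_k^{(m_k)}}\not\equiv0,\qquad \frac{\del F}{\del\kappa_j^{(m_j)}}\equiv0\quad\text{for all $j$ conjugate to $k$}.
$$

We will also need a pointwise version. Let $Z\subset X_m$ and $\Lambda\ge1$. Mirror $k$ is \textbf{$\Lambda$-isolated at $y\in Z$} if there is a linear form $\xi$ with $|\xi|\le\Lambda$ such that
\begin{itemize}
\item $|\xi(y'-y)|\le\Lambda|y'-y|^2$ for all $y'\in Z$;
\item the coefficient of $\kappa_k^{(m_k)}$ in $\xi$ is $1$;
\item the coefficient of $\kappa_j^{(m_j)}$ is $0$ whenever $j\ne k$ and $|J_{jk}(y)|\le1/\Lambda$.
\end{itemize}

\section{Overview of the Proofs}\label{sec_overview}

Throughout, $C$ denotes an absolute constant which may change from line to line, and $|\cdot|$ applied to a set is Lebesgue measure. A chain defined for $x$ in a square $Q$ is \textbf{$K$-bounded} if the first and second derivatives of $s_k,\phi_k,l_k$ are bounded by $K$ on $Q$, if $1/K\le l_k\le K$ and $\beta_k\ge1/K$ there, and if each $\kappa_k$ is defined on $\R$ with $C^2$ norm at most $K$. Our theorems follow from one local statement.

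\begin{proposition}\label{prop_local}
There is an absolute constant $C_0$ with the following property. Let $p\ge2$, $1\le q\le p$ and $K\ge R=\exp\exp(p^{C_0})$. Consider a $K$-bounded chain with $\gamma_q=\gamma_0$ on a square $Q$ of side $1/K$. Then
$$
\big|\{x\in Q:\ |(s_q,\phi_q)(x)-x|\le K^{-R}\}\big|<|Q|/p .
$$
\end{proposition}

\begin{framed}
\begin{center}\textbf{Outline of proof:}\end{center}
\begin{enumerate}
\item \textit{(Excluding perfect blocks)} Theorem A implies that analytic mirrors cannot form a sharp real image of an open set. \textbf{This is done in Section \ref{sec_perfect}.}
\item \textit{(Isolating a mirror)} We deduce that on every admissible manifold some mirror of low order is isolated. \textbf{This is done in Section \ref{sec_isolate}.}
\item \textit{(Gaining a derivative)} An isolated mirror has one more approximate derivative. \textbf{This is done in Section \ref{sec_gain} and Appendix \ref{app_differences}.}
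\item \textit{(Descending)} The jets of the almost periodic orbits lie near a semialgebraic set. At each stage, either a mirror gains a derivative or the set loses a dimension. This cannot go on, which proves Proposition \ref{prop_local}. \textbf{This is done in Section \ref{sec_descent}.}
\item \textit{(Counting eigenvalues)} We pass to the billiard flow and then to the spectrum. \textbf{This is done in Sections \ref{sec_flow} and \ref{sec_spectrum} and Appendix \ref{app_beams}.}
\end{enumerate}
\end{framed}

The outcome of steps 1 and 2 is an exact algebraic statement.

\begin{lemma}\label{lem_isolate}
On every admissible $W\subset X_m$, some mirror $k$ with $m_k\le4q+2$ is isolated.
\end{lemma}

For steps 3 and 4 we fix a chain as in Proposition \ref{prop_local}. We put $B=\exp(p^{C_1})$ and $\Gamma=e^B$, where $C_1$ is a large absolute constant. A \textbf{state} with parameters $(K,R,\sigma)$, where $K\ge R$ and the chain is $K$-bounded, consists of:
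\begin{itemize}
\item orders $m$ with $1\le m_k\le 4q+3$, and a closed semialgebraic set $Z\subset P_m$;
\item a square $Q'\subset Q$ of side at least $1/K$, and a measurable set $E\subset Q'$ with $|E|\ge\sigma|Q'|$;
\item functions $g_{k,r}$ on $\R$, $0\le r\le m_k$, bounded by $K$ and $K$-Lipschitz, with $g_{k,0}=\kappa_k$.
\end{itemize}
Let $y(x)\in X_m$ have coordinates $w_k(x)$, $l_k(x)$, $g_{k,r}(s_k(x))$, and let $\eps=K^{-R}$. We require
\begin{gather}
|g_{k,r}(s')-g_{k,r}(s)-g_{k,r+1}(s)(s'-s)|\le K(s'-s)^2+\eps\quad(r<m_k,\ s,s'\in s_k(E)),\label{eq_S1}\\
\dist(y(x),Z)\le\eps\quad(x\in E).\label{eq_S2}
\end{gather}
From \eqref{eq_S1} and Taylor's formula for $s_k,w_k,l_k$ we get, for $x,x'\in E$,
\begin{equation}\label{eq_compat}
\Big|\pi y(x')-\pi y(x)-\sum_aV_a(y(x))(x'_a-x_a)\Big|\le K^C(|x'-x|^2+\eps).
\end{equation}
Let $X(L)\subset X_m$ be the compact set where all coordinates are at most $L$ in absolute value and $w_k,l_k\ge1/L$. Then $y(x)\in X(2K)$. The functions $V_a$ and $J_{ij}$ are $K^\Gamma$-Lipschitz on $X(3K)$. We will always have $K\geq R\ge\Gamma$, so factors such as $C^p$ and $1/\sigma$ can be absorbed into $K^C$.

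\begin{lemma}\label{lem_gain}
Consider a state with $\sigma\ge1/B$ and $R\ge\Gamma^2$, and a mirror $k$ with $m_k\le4q+2$. Suppose that for each $x\in E$, the point $y(x)$ is within $\eps$ of a point of $Z$ at which $k$ is $K$-isolated. Then there is a state with $m_k$ increased by one, with the set $Z\times\R$, and with parameters $(K',R^{1/B},1/8)$ for some $K'\ge K$.
\end{lemma}

Before proving these statements, we deduce Theorem \ref{thm_order}.

\begin{center}\textbf{Proof of Theorem \ref{thm_order}}\end{center}

\begin{proof}
Let $p=q$ and $R=\exp\exp(q^{C_0})$, and suppose that $x_0$ is absolutely periodic of order $n\ge R$. Let $Q$ be the square of side $1/K$ centered at $x_0$. For large $K$ the chain along the orbit is $K$-bounded on $Q$, and $|f^q(x)-x|=O(K^{-n-1})\le K^{-R}$ on all of $Q$. This contradicts Proposition \ref{prop_local}.

Hence at each $q$-periodic point, some partial derivative (possibly of order zero) of a component of $f^q-\mathrm{id}$ vanishes and has nonzero gradient. There are countably many such functions, and the regular zeros of each lie on countably many smooth curves.
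\end{proof}

\section{Excluding Perfect Blocks}\label{sec_perfect}

For $0\le i<j\le q+1$ with $j-i\geq2$, the \textbf{block} $(i,j)$ consists of the mirrors $i+1,\dots,j-1$. Its variables are the angles and curvature jets of these mirrors and the lengths between them. The derivations $\del/\del s_{i+1}$ and $\del/\del\phi_{i+1}$ preserve the ring of block variables, and so the forms $a_i$ and $z_k,a_k$, $i<k<j$, are intrinsic to the block.

Consider the pencil of rays through the point at distance $t$ before mirror $i+1$. By \eqref{eq_structure}, moving along this pencil is the derivation $Y$ of $\mathcal R[t]$ given by
$$
a_i(Y)=1,\qquad z_{i+1}(Y)=t,\qquad Yt=t\cot\phi_{i+1}.
$$
Put $u=z_{j-1}(Y)$ and $v=a_{j-1}(Y)$. These are affine in $t$ and have no common zero. The outgoing rays focus at distance $t'=u/v$ after mirror $j-1$. Along the pencil, this focus moves with velocity $(Yt'+u\cot\phi_{j-1})e^{i\alpha_{j-1}}=v^{-2}\Psi\, e^{i\alpha_{j-1}}$, where
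$$
\Psi(t)=v\,Yu-u\,Yv+uv^2\cot\phi_{j-1}.
$$
This is a polynomial in $t$. Its coefficients are functions of the block variables, and contain the curvatures and their first derivatives only. For $i<k<j$, the vector $(u,v)$ is the image of $(z_k(Y),a_k(Y))$ under a matrix of determinant $1$ that does not contain $\kappa_k$. Also, $Y(a_k(Y))$ contains $\kappa_k'$ through the single term $2\kappa_k'z_k(Y)^2/\beta_k^2$. Therefore
\begin{equation}\label{eq_coma}
\frac{\del\Psi}{\del\kappa_k'}=-\frac{2\,z_k(Y)^3}{\beta_k^2}.
\end{equation}
Here $z_k(Y)$ is a nonzero affine function of $t$, and it equals $J_{ik}$ at $t=l_i$.

We call a block of actual mirrors \textbf{perfect} if $\Psi$ vanishes for all $t$ on an open set of rays, and for one of these rays there is $t>0$ with $0<t'<\infty$.

\begin{lemma}\label{lem_perfect}
There is no perfect block of analytic mirrors.
\end{lemma}

\begin{proof}
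Suppose there is one, with $n$ mirrors. After moving the base ray slightly, none of its angles of reflection is $\pi/2$. Let $O$ and $O'$ be the points of the base ray at distance $t$ before and $t'$ after the block.

We first recall Maxwell's argument. Since $\Psi=0$, the pencil through a point $b$ near $O$ goes to the pencil through a point $g(b)$ near $O'$. Let $e$ and $e'$ be the initial and final directions of a ray. By the first variation formula, the optical length $\ell$ from $b$ to $g(b)$ does not depend on $e$, and $(dg)^{\mathsf T}e'=e+\nabla\ell$. Thus $(dg)^{\mathsf T}$ maps an arc of the unit circle onto an arc of the unit circle centered at $\nabla\ell$. This forces $\nabla\ell=0$ and $dg$ to be orthogonal. So $g$ is an isometry of the plane, and the block acts on rays as $g$.

We now fold the base ray into a closed polygon. Around each of its $n$ vertices, cut out a corner with two very short arms, together with its mirror. Place congruent copies of these corners in a very small disc, with every second copy reversed in orientation, so that no three of the $3n$ vertices and tips are collinear. Join the outgoing tip of each corner to the incoming tip of the next, cyclically, by a path with two sides. Choose its length so that the distance along the polygon between consecutive curved mirrors is the original one, and is $t'+t$ from the last to the first. The middle vertex of such a path is then free to move on an ellipse, so we can arrange that no three vertices of the whole polygon are collinear. At the $3n$ vertices that have no mirror yet, place flat mirrors that make the polygon a billiard trajectory.

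Flat mirrors act on rays as reflections of the plane. There are three of them between consecutive curved mirrors, which agrees with our choice of orientations. Hence the return map on rays near the polygon is an isometry. It preserves the oriented line that arrives at the first curved mirror, and by our choice of the last length it fixes the copy of $O$ on that line. So its square is the identity, and all nearby trajectories are periodic.

Finally, put a small smooth obstacle behind each mirror, having an arc of that mirror in its boundary. Remove these obstacles from a large disc. The resulting domain has an open set of periodic trajectories, contrary to Theorem A.
\end{proof}

Let $W$ be admissible. We say that a block is \textbf{perfect on $W$} if all coefficients of $\Psi$ vanish on $W$, and at some point of $W$ there is $t>0$ with $0<t'<\infty$.

\begin{lemma}\label{lem_frobenius}
A block of $n$ mirrors, each with $m_k\ge n+2$, is not perfect on $W$.
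\end{lemma}

\begin{proof}
Suppose it is. Let $\mathbb F_r$ be the field of functions on $W$ generated over $\R$ by the block variables with at most $r$ derivatives of the curvatures. By \eqref{eq_closure}, $\del=\del/\del s_{i+1}$ and $\del'=\del/\del\phi_{i+1}$ induce derivations $\mathbb F_r\to\mathbb F_{r+1}$ for $r\le n+1$.

For $r\ge1$ let $d_r\le n$ be the transcendence degree of $\mathbb F_r$ over $\mathbb F_{r-1}$, and let $\{\kappa_k^{(r)}:k\in S\}$ be a transcendence basis. Both derivations map $\mathbb F_{r-1}$ and this basis into
$$
\mathbb F_r+\sum_{k\in S}\mathbb F_r\,\kappa_k^{(r+1)},
$$
so they map all of $\mathbb F_r$ there. Since no $ds_k$ is zero, every $\kappa_k^{(r+1)}$ lies in this space, and so $d_{r+1}\le d_r$. Hence $d_{r+1}=d_r$ for some $1\le r\le n+1$. For this $r$ the elements $\kappa_k^{(r+1)}$, $k\in S$, are algebraically independent over $\mathbb F_r$.

Setting them equal to zero turns $\del,\del'$ into derivations $\bar\del,\bar\del'$ of $\mathbb F_r$ to itself. These agree with $\del,\del'$ on $\mathbb F_{r-1}$, and they kill $\kappa_k^{(r)}$ for $k\in S$. Their commutator vanishes on $\mathbb F_{r-1}$ and on the transcendence basis, so it is zero.

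We now have two commuting rational vector fields on the Zariski closure of the projection of $W$ to the generators of $\mathbb F_r$. The points of $W$ that admit positive $t,t'$ form an open set, whose projection is Zariski dense. Choose in this projection a nonsingular point at which both fields are regular, and follow their flows. We obtain analytic functions $\phi_k,l_k,\kappa_k,\kappa_k'$ of two variables. They satisfy \eqref{eq_structure}, with the last equation for $r=0$, and they annihilate the coefficients of $\Psi$.

The forms $z_k/\beta_k$ are closed, since this is a formal consequence of \eqref{eq_structure}. Write them as $ds_k$. Then $d\kappa_k=\kappa_k'\,ds_k$ shows that $\kappa_k$ is an analytic function of $s_k$. Take mirrors with these curvature functions, placed according to the initial lengths and angles. By uniqueness for \eqref{eq_structure}, the lengths and angles of this block are the functions that we found. So it is perfect, contradicting Lemma \ref{lem_perfect}.
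\end{proof}

\section{Isolating a Mirror}\label{sec_isolate}

In this section we prove Lemma \ref{lem_isolate}.

\begin{proof}
Let $M=4q+2$, and suppose that no mirror with $m_k\le M$ is isolated on $W$. We prove by induction on $j-i$ that
\begin{equation}\label{eq_induction}
\text{if $i<j$ are conjugate on $W$, then $m_k\ge M-3(j-i)$ for all $i\le k\le j$.}
\end{equation}
Adjacent mirrors are never conjugate. Fix a conjugate pair $i<j$, and put $b=M-3(j-i-1)$, so that $q+2\le b\le M$. Call $k$ \emph{inner} if $i<k<j$. By induction,
\begin{equation}\label{eq_new}
\text{an inner mirror with $m_k<b$ is conjugate to none of the mirrors $i,\dots,j$.}
\end{equation}

Consider the block $(i,j)$. At $t=l_i$ the derivation $Y$ is $\del/\del\phi_i$, and $J_{ij}=0$ says that $t'=l_{j-1}$ on $W$. We differentiate this, using \eqref{eq_closure} and $Yl_{j-1}=-u\cot\phi_{j-1}$, and get $\Psi(l_i)=0$ on $W$.

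Let $D$ be a constant combination of $\del/\del s_{i+1}$ and $\del/\del\phi_{i+1}$ such that no $Ds_k$ vanishes identically on $W$. Applied to block variables, $D$ raises the number of derivatives of the curvatures by at most one. By \eqref{eq_structure}, $Dl_i$ is a function of $l_i$, $\phi_i$ and the block variables. For $r\ge2$,
\begin{equation}\label{eq_end}
D^rl_i=-\beta_i^{-1}(Ds_i)^r\kappa_i^{(r-2)}+\dots,
\end{equation}
where the dots contain $l_i$, $\phi_i$, lower derivatives of $\kappa_i$, and block variables with at most $r-1$ derivatives of the curvatures.

\emph{The coefficients of $\Psi$ do not all vanish on $W$.} Suppose that they do. Choose a real number $t_0$ at which no $z_k(Y)$ vanishes identically on $W$. Let $k$ be an inner mirror with the smallest $m_k$. By \eqref{eq_closure}, the function $F=D^{m_k-1}\Psi(t_0)$ vanishes on $W$. It involves only inner mirrors, and by \eqref{eq_coma} its derivative in $\kappa_k^{(m_k)}$ is not identically zero. If $m_k<b$, then \eqref{eq_new} shows that $k$ is isolated, which we have excluded. So all inner mirrors have $m_k\ge b\ge q+2$. But the block is perfect on $W$, with $t=l_i$ and $t'=l_{j-1}$. This contradicts Lemma \ref{lem_frobenius}.

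\emph{The inductive step.} Let $r$ be the minimum of $m_i+2$ and the numbers $m_k-1$ for inner $k$. Suppose that $r+1<b$.

If $r=m_k-1$ for an inner $k$, take $F=D^r(\Psi(l_i))$. This is a function on $X_m$ which involves only the mirrors $i,\dots,j-1$, and it vanishes on $W$ by \eqref{eq_closure}. Its derivative in $\kappa_k^{(m_k)}$ is $-2J_{ik}^3\beta_k^{-2}(Ds_k)^r$. By \eqref{eq_new}, $k$ is isolated, a contradiction.

Otherwise $r=m_i+2$, and $m_k>r+1$ for all inner $k$. Since $\Psi$ is a nonzero polynomial with root $l_i$, there is $\nu\ge0$ such that $\Psi^{(\nu)}(l_i)\equiv0$ and $\Psi^{(\nu+1)}(l_i)\not\equiv0$ on $W$. Take $F=D^r(\Psi^{(\nu)}(l_i))$. The only top coordinate in $F$ is $\kappa_i^{(m_i)}$, and by \eqref{eq_end} its coefficient is $-\Psi^{(\nu+1)}(l_i)\beta_i^{-1}(Ds_i)^r$. So $i$ is isolated, again a contradiction.

Hence $r+1\ge b$. This gives $m_k\ge b$ for inner $k$, and $m_i\ge b-3$. The same argument for the reversed chain, in which $\phi_k$ is replaced by $\pi-\phi_k$, gives $m_j\ge b-3$. This proves \eqref{eq_induction}.

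\emph{Conclusion.} Consider the block $(0,q+1)$, made of the mirrors $1,\dots,q$. Since $W\subset P_m$, we have $u=z_0(Y)=l_0-t$ and $v=1$ on $W$. By \eqref{eq_closure} and \eqref{eq_structure}, $Yu=-u\cot\phi_0$ and $Yv=0$ on $W$. As $\phi_q=\phi_0$, we get $\Psi\equiv0$. Taking $t=t'=l_0/2$, we see that the block is perfect on $W$.

Let $k$ be a mirror of this block with the smallest $m_k$. If $m_k<q+2=M-3q$, then by \eqref{eq_induction} it is conjugate to no other mirror, and $F=D^{m_k-1}\Psi(t_0)$ isolates it as above. So $m_k\ge q+2$, which contradicts Lemma \ref{lem_frobenius}.
\end{proof}

\section{Gaining a Derivative}\label{sec_gain}

In this section we prove Lemma \ref{lem_gain}. We use the following statement in one variable, which is proved in Appendix \ref{app_differences}. Here $\Delta_hg(s)=g(s+h)-g(s)$.

\begin{lemma}\label{lem_differences}
There is an absolute constant $c_0>0$ with the following property. Let $n\ge3$, $M\ge2^n$ and $e^{-M}\le\delta\le1$. Let $I$ be an interval with $1/M\le|I|\le1$, and let $G\subset I$ satisfy $|I\setminus G|\le c_0n^{-3}|I|$. Let $g$ be bounded by $M$ and $M$-Lipschitz, and suppose that
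$$
|\Delta_h^ng(s)|\le M(h^2+\delta)\quad\text{whenever } s,s+h,\dots,s+nh\in G.
$$
Then there are a set $G'\subset G$ with $|I\setminus G'|\le|I|/4$ and a function $g^+$ on $\R$, bounded by $M^C$ and $M^C$-Lipschitz, such that
$$
|g(s')-g(s)-g^+(s)(s'-s)|\le M^C\big((s'-s)^2+\delta^{1/2}\big)\quad\text{for }s,s'\in G'.
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_gain}]
\emph{A functional inequality.} Write $g_j=g_{j,m_j}$. For $x\in E$, take the linear form $\xi$ given by the hypothesis. By \eqref{eq_S2}, $|\xi(y(x')-y(x))|\le K^C(|x'-x|^2+\eps)$ for all $x'\in E$. By \eqref{eq_compat}, the coordinates that are not top contribute an affine function of $x'$, up to the same error. So there are numbers $b_j(x)$, with $|b_j|\le K$ and $b_k=1$, and an affine function $A_x$ with gradient at most $K^C$, such that
\begin{equation}\label{eq_functional}
\Big|\sum_jb_j(x)\,g_j(s_j(x'))-A_x(x')\Big|\le K^C(|x'-x|^2+\eps)\quad\text{for }x'\in E.
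\end{equation}
Moreover $b_j(x)=0$ if $j\ne k$ and $|J_{jk}(x)|<1/(2K)$. After losing a factor $2^q$ in the measure of $E$, we may assume that the set $S$ of $j\ne k$ with $|J_{jk}(x)|\ge1/(2K)$ is the same for all $x\in E$.

\emph{Choosing a scale.} Subdivide $Q'$ into squares of side about $K^{-C}$, and keep one in which $E$ is densest. On it, $|J_{jk}|\ge1/(4K)$ for $j\in S$. Also $(s,\tau)=(s_k,\phi_k)$ is a coordinate system there, with nearly constant Jacobian, and with $C^2$ bounds $K^C$ in both directions. Subdividing again, we find a square in the coordinates $(s,\tau)$ in which $E$ has density at least $2^{-q-2}\sigma$. We take its side $r_0$ to be the reciprocal of an integer, with $K^{-C}\le r_0\le1/K$.

Put $n=q+2$ and $\eta=c_02^{-n-3}n^{-3}$. Let $b$ be the smallest integer with $(1-\eta)^b<2^{-q-2}\sigma$; then $b\le B^{1/2}$ if $C_1$ is large. Let $A=\lfloor R^{1/(2b)}\rfloor$ and $r_i=r_0^{A^i}$, so that $r_b\ge\eps$. Let $E_i$ be the union of the grid squares of side $r_i$ that meet $E$. By the choice of $b$, there is $i<b$ with $|E_{i+1}|\ge(1-\eta)|E_i|$. Hence there is a grid square $I\times I'$ of side $r_i$ in which $E^+=E_{i+1}\cap(I\times I')$ has density at least $1-\eta$.

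Put $H=1/r_i\ge K$ and $\delta=r_{i+1}=H^{-A}$. Each point of $E^+$ is within $2\delta$ of a point of $E$, and all our functions are Lipschitz. So \eqref{eq_S1}, \eqref{eq_S2} and \eqref{eq_functional} hold on $E^+$, with $\eps$ replaced by $H^C\delta$.

\emph{Eliminating the other mirrors.} Let $G$ be the set of $s\in I$ for which at most a fraction $2^{-n-3}$ of the segment $\{s\}\times I'$ lies outside $E^+$. Then $|I\setminus G|\le c_0n^{-3}|I|$. We claim that
\begin{equation}\label{eq_differences}
|\Delta_h^ng_k(s)|\le H^C(h^2+\delta)\quad\text{whenever } s,s+h,\dots,s+nh\in G.
\end{equation}
Since $g_k$ is bounded, we may assume that $|h|\le H^{-C}$. For $j\in S$, let $\vartheta_j(\tau)=-\del_ss_j/\del_\tau s_j$, evaluated at $(s,\tau)$. This is the slope of the level curve of $s_j$. Since $\del_\tau s_j=J_{kj}/\beta_j$, both $\vartheta_j$ and $\vartheta_j'$ are bounded by $H^C$. Enlarge $S$ to a set of $n$ indices, with $\vartheta_j=0$ for the new ones. For each subset $U$ of these indices put
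$$
x_U(\tau)=\Big(s+h\,\#U,\ \tau+h\sum_{j\in U}\vartheta_j(\tau)\Big).
$$
Let $\tau$ range over the middle half of $I'$. The second coordinate of $x_U$ stays in $I'$ and has derivative at least $1/2$, and the first coordinate lies in $G$. So $x_U(\tau)\notin E^+$ only on a set of measure at most $2^{-n-2}|I'|$. There are $2^n$ subsets, so for some $\tau$ all the points $x_U$ lie in $E^+$.

Apply \eqref{eq_functional} with $x=x_\emptyset$ and $x'=x_U$, and take the sum over $U$ with signs $(-1)^{\#U}$. For $j\in S$, the values of $s_j$ at $x_U$ and $x_{U\cup\{j\}}$ differ by at most $H^Ch^2$. So the terms with $g_j$ cancel in pairs, up to this error. The function $A_x$ is affine in $(s,\tau)$ up to a quadratic error, and the $x_U$ are the vertices of a projected parallelepiped, so these terms cancel too. What remains is \eqref{eq_differences}.

\emph{The new state.} Since $A\le R\le H$, we have $\delta\ge e^{-H^2}$. So Lemma \ref{lem_differences} applies with $M=H^C$. Put $g_{k,m_k+1}=g^+$. The set $E^+\cap(G'\times I')$ has density at least $1/2$ in $I\times I'$, and hence density at least $1/8$ in some square of side at least $H^{-C}$ in the coordinates $x$. On it, \eqref{eq_S1} and \eqref{eq_S2} hold for the new orders and the set $Z\times\R$, with constant $K'=H^C$ and error $H^{C-A/2}$. This error is at most $(K')^{-R^{1/B}}$, because $b\le B^{1/2}$ and $R\ge e^{2B}$.
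\end{proof}

\section{Descending through Semialgebraic Sets}\label{sec_descent}

We say that a set has \textbf{complexity} at most $d\ge2$ if it is defined without quantifiers by at most $d$ integer polynomials, whose degrees and bit sizes are at most $d$. We use effective quantifier elimination \cite[Theorem 14.16]{BPR} in the following form. A first order formula in $n$ variables, free or quantified, built from at most $d$ such polynomials, defines a set of complexity at most $d^{2^{Cn}}$.

\begin{lemma}\label{lem_effective}
Let $\mathcal S\subset[2,\infty)\times(0,1]$ have complexity at most $d$. Suppose that $(L,\rho)\in\mathcal S$ remains true when $L$ or $\rho$ is decreased, and that for each $L$ it is true for some $\rho$. Then $(L,L^{-Cd})\in\mathcal S$ for all $L\geq 2$.
\end{lemma}

\begin{proof}
For an integer $L$, the supremum of the allowed $\rho$ is either $1$ or a positive root of a nonzero integer polynomial with coefficients at most $(d+1)2^dL^d$. By Cauchy's bound it is at least $L^{-4d}$. The general case follows by monotonicity.
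\end{proof}

Let $Z\subset P_m$ be closed and semialgebraic. We call $y\in Z$ \textbf{$(L,\rho)$-tangent} if for $a=1,2$ there are $0<t\le\rho$ and $y'\in Z$ with
$$
|y'-y|\le Lt,\qquad|\pi(y'-y)-tV_a(y)|\le\rho t.
$$
We call $y$ \textbf{$(L,\rho)$-exceptional} if it is $(L,\rho)$-tangent and no mirror with $m_k\le4q+2$ is $\rho^{-1}$-isolated at $y$. Let $Z^0$ be the set of points of $Z$ which, for some $L$, are limits of $(L,\rho)$-exceptional points with $\rho\to0$. Let $Z^-$ be the closure of $Z^0$ in $X_m$.

\begin{lemma}\label{lem_dimension}
If $Z$ is nonempty, then $\dim Z^-<\dim Z$.
\end{lemma}

\begin{proof}
Otherwise $Z^0$ contains a nonempty connected semialgebraic analytic manifold $W$ which is open in $Z$. At a point of $W$, the bounded secants $(y'-y)/t$ have subsequential limits tangent to $W$. So $W$ is admissible. Let $k$ and $F$ be given by Lemma \ref{lem_isolate}. Choose $y_0\in W$ at which $\del F/\del\kappa_k^{(m_k)}\ne0$ and $J_{jk}\ne0$ for all $j\neq k$ not conjugate to $k$. For $y\in Z$ near $y_0$, a multiple of $dF(y)$ shows that $k$ is $\Lambda$-isolated at $y$, with $\Lambda$ independent of $y$. Here the required inequality is Taylor's formula for $y'$ near $y_0$, and is trivial for other $y'$. Thus $y_0\notin Z^0$, a contradiction.
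\end{proof}

We will start with $Z=P_{(1,\dots,1)}$ and apply two operations. The first is $Z\mapsto Z^-$. The second is $Z\mapsto Z\times\R$, which raises some $m_k\le4q+2$ by one. The second can be applied at most $(q+1)(4q+2)$ times. So by Lemma \ref{lem_dimension}, every such sequence reaches the empty set within $Cq^2$ steps.

The set $Z^-$ is defined from $Z$ by a formula with at most $Cq^3$ variables. Hence all sets in these sequences have complexity at most $\exp\exp(p^C)$. By compactness, for each $L$ there is $\rho$ such that the $(L,\rho)$-exceptional points of $X(L)$ are within $1/L$ of $Z^-$. We apply quantifier elimination and Lemma \ref{lem_effective} to this statement. If $C_1$ is large enough, then for all these $Z$ and all $L\geq2$,
\begin{equation}\label{eq_dichotomy}
\text{every $(L,L^{-\Gamma})$-exceptional point of $Z\cap X(L)$ is within $1/L$ of $Z^-$.}
\end{equation}
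In the same way, a point of $X(L)$ at which the equations of $P_{(1,\dots,1)}$ hold up to $L^{-\Gamma}$ is within $1/L$ of $P_{(1,\dots,1)}$.

\begin{center}\textbf{Proof of Proposition \ref{prop_local}}\end{center}

\begin{proof}
We begin with an observation. Let $E$ be a subset of a square of side at least $\eps^{1/4}$. Call $x\in E$ \emph{accompanied} if for $a=1,2$ there is $t\in[\eps^{1/2},\eps^{1/4}]$ with $x+te_a\in E$, where $e_1,e_2$ is the standard basis. On a segment of length $\eps^{1/4}$ parallel to $e_a$, the points that fail this condition for $a$ form a set of diameter at most $\eps^{1/2}$. So the points that are not accompanied have density at most $4\eps^{1/4}$ in the square. Below, this is always less than half the density of $E$.

\emph{The first state.} Suppose that the set $E$ in the proposition has density at least $1/p$, and put $\eps=K^{-R}$. Take $m=(1,\dots,1)$ and $g_{k,1}=\kappa_k'$. At an accompanied point, the differential of $(s_q,\phi_q)$ is within $K^C\eps^{1/4}$ of the identity, and $|\kappa_q-\kappa_0|\le K\eps$. So the equations of $P_m$ hold at $y(x)$ up to $K^C\eps^{1/4}$. Taking $L=K^{R^{1/2}}$, we get a state with $Z=P_m$ and parameters $(K,R^{1/2},1/(2p))$.

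\emph{One step.} Consider a state whose set $Z$ belongs to one of our sequences, with parameters $(K,R,\sigma)$ satisfying $R\ge\Gamma^8$ and $\sigma\ge(2q+4)/B$. Put $\eps=K^{-R}$, $L=K^{R^{1/2}}$ and $\rho=L^{-\Gamma}$. Let $x\in E$ be accompanied, and let $\bar y\in Z$ be within $\eps$ of $y(x)$. By \eqref{eq_S2} and \eqref{eq_compat}, $\bar y$ is $(L,\rho)$-tangent, since $K^{C+\Gamma}\eps^{1/4}\le\rho$. By \eqref{eq_dichotomy}, either $\bar y$ is within $1/L$ of $Z^-$, or some mirror with $m_k\le4q+2$ is $\rho^{-1}$-isolated at $\bar y$. One of these $q+2$ alternatives holds on a subset of $E$ of density at least $\sigma'=\sigma/(2q+4)$.

For the first alternative, we get a state with the set $Z^-$ and parameters $(K,R^{1/3},\sigma')$. For the others, we regard the subset as a state with parameters $(\rho^{-1},R^{1/3},\sigma')$ and apply Lemma \ref{lem_gain}. In every case, we have applied one of the two operations to $Z$, and we have replaced $R$ by at least $R^{1/(3B)}$.

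\emph{Iteration.} During $Cq^2$ steps the density stays above $(2p+4)^{-Cp^2}\ge(2q+4)/B$. The exponent stays above $\Gamma^8$ provided that the original one satisfies $\log R\ge16B(3B)^{Cp^2}$, which holds if $C_0$ is large. So we reach a state in which $Z$ is empty and $E$ is not. This contradicts \eqref{eq_S2}.
\end{proof}

\section{Measuring the Almost Periodic Trajectories}\label{sec_flow}

From now on, constants in $O(\cdot)$ may depend on $\Omega$, the exponents $C$ are absolute, and $T\ge T_0(\Omega)$. Let $d(x)$ be the distance to $\del\Omega$, and let
$$
\mathcal G_\delta=\{(x,e)\in\overline\Omega\times S^1:\ d(x)\le\delta^2,\ |e\cdot\nabla d(x)|\le\delta\}.
$$
We prove Theorem \ref{thm_measure} in a slightly stronger form.

\begin{proposition}\label{prop_flow}
Outside a set of measure at most $1/T$, the trajectory of $\zeta$ avoids $\mathcal G_{1/T^2}$ for $|t|\le2T$, and $\dist(\Phi^t\zeta,\zeta)>\eps_T$ for $1/T\le|t|\le T$.
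\end{proposition}

\begin{proof}
Let $\delta=T^{-2}$. Near the boundary, $|e\cdot\nabla d|$ is continuous through reflections and Lipschitz in time. So a trajectory that meets $\mathcal G_\delta$ stays in $\mathcal G_{O(\delta)}$ for time $\delta$, and this set has measure $O(\delta^3)$. Since the flow preserves measure, the trajectories that meet $\mathcal G_\delta$ for some $|t|\le2T$ have measure $O(T\delta^2)$. We discard them, and also the points with $d\le\delta$.

Each chord of a remaining trajectory leaves the collar $\{d\le\delta^2\}$ with $|e\cdot\nabla d|>\delta$, and enters it again in the same way only to reach its endpoint. So $\beta_k>\delta$ and $l_k\ge\delta^2$. The billiard map is then defined on a $\delta^C$-neighborhood of each collision, with $C^2$ bounds $\delta^{-C}$. There are $O(T^5)$ collisions up to time $2T$.

Suppose that $\dist(\Phi^t\zeta,\zeta)\le\eps_T$ with $1/T\le t\le T$; negative times are symmetric. Let $x$ be the first collision of $\zeta$, and let $q$ be the number of collisions up to time $t$. Then $q\ge1$ and $|f^q(x)-x|\le\delta^{-C}\eps_T$.

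Take $p=T^8$ and $K=R=\exp\exp(p^{C_0})$, and divide the phase space of $f$ into squares of side about $1/K$. On the square containing $x$, the chain of the next $q$ collisions is $K$-bounded, since $\delta^{-Cq}\le K$. If the constant in the definition of $\eps_T$ is large, then $\delta^{-C}\eps_T\le K^{-R}$. By Proposition \ref{prop_local}, such points $x$ have measure $O(1/p)$ for each $q$. Summing over $q$, the corresponding $\zeta$ have measure $O(T^{-3})$. The total that we removed is $O(T^{-2})\le1/T$.
\end{proof}

\section{Counting Eigenvalues}\label{sec_spectrum}

Let $\del\Omega$ be $C^\infty$. Put $\mu_j=\lambda_j^{1/2}$ and $N_1(\mu)=\#\{j:\mu_j\le\mu\}$, and let $e_j$ be orthonormal eigenfunctions. We use two known results, both valid for Dirichlet and for Neumann conditions.

The first is the expansion of the wave trace at $t=0$ \cite{Ivrii,Melrose2}. There is $t_0\in(0,1]$ such that if $\rho$ is an even Schwartz function, with $\hat\rho$ supported in $(-t_0,t_0)$ and equal to $1$ near $0$, then
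\begin{equation}\label{eq_short}
(N_1*\rho)(\mu)=\frac{\area(\Omega)}{4\pi}\mu^2\mp\frac{\mathcal L(\del\Omega)}{4\pi}\mu+O(\log\mu).
\end{equation}
The second is the bound for spectral clusters (see \cite{SS}):
\begin{equation}\label{eq_cluster}
\sum_{|\mu_j-\mu|\le1}|e_j(x)|^2=O(1+\mu)\quad\text{uniformly for }x\in\overline\Omega.
\end{equation}
We also fix an even Schwartz function $\chi\ge0$, with $\chi\ge1$ on $[-1,1]$ and $\hat\chi$ supported in $(-1/4,1/4)$.

\begin{lemma}\label{lem_trace}
Fix $t_1>0$. Let $\psi$ be supported in $\{t_1\le|t|\le T\}$, with each derivative bounded independently of $T$. Then for $\mu\ge\exp\exp\exp(T^C)$,
$$
\sum_j\hat\psi(\mu-\mu_j)=O(\mu/T).
$$
\end{lemma}

\begin{proof}
We have $\hat\psi(\nu)=O(T(1+|\nu|)^{-n})$ for every $n$, so terms with $|\mu_j-\mu|>\mu^{1/2}$ are negligible in all the sums below. Let $h=1/\mu$ and $\delta=T^{-2}$. For $d(y)>\delta$ and $\xi\in\R^2$, let
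$$
v_{y,\xi}(x)=(\pi h)^{-1/2}\,\chi_0\Big(\frac{x-y}{\delta}\Big)\exp\Big(\frac{i\,\xi\cdot x}{h}-\frac{|x-y|^2}{2h}\Big).
$$
Here $0\le\chi_0\le1$ is a smooth cutoff, supported in the disc of radius $1/2$ and equal to $1$ near $0$. By Plancherel's theorem,
\begin{equation}\label{eq_resolution}
1=\int_\Omega(1-\Theta)|e_j|^2dx+\int_{d(y)>\delta}\int_{\R^2}|\langle e_j,v_{y,\xi}\rangle|^2\frac{d\xi\,dy}{(2\pi h)^2},
\end{equation}
where $0\le\Theta\le1$, and $\Theta=1-O(h^\infty)$ where $d>2\delta$. We multiply by $\hat\psi(\mu-\mu_j)$ and sum over $j$. By \eqref{eq_cluster}, the first term contributes $O(T\delta\mu)=O(\mu/T)$.

The $L^2$ norm of $(h^2\Delta+|\xi|^2)^nv_{y,\xi}$ is $O((h^{1/2}(1+|\xi|)/\delta)^n)$, and $h\mu_j$ is close to $1$. So the region $||\xi|-1|>1/2$ is negligible. Write $\xi=re$ with $|e|=1$ and $1/2\le r\le3/2$. Let $\mathcal B$ be the exceptional set of Proposition \ref{prop_flow}, applied with $T^4$ in place of $T$, so that $|\mathcal B|\le T^{-4}$.

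\emph{Points $(y,e)\in\mathcal B$.} Let $\mu/2\le\mu'\le2\mu$, and put $\chi_1(\nu)=\chi(\delta(\mu'-\nu))+\chi(\delta(\mu'+\nu))$. This function is even, and its Fourier transform is supported in $|t|<\delta/4$. By finite speed of propagation, $\chi_1(\sqrt{-\Delta})$ acts on $v=v_{y,re}$ as it does in $\R^2$. Thus
$$
\sum_{|\mu_j-\mu'|\le1}|\langle e_j,v\rangle|^2\le(2\pi)^{-2}\int\chi_1(|\eta|)\,|\hat v(\eta)|^2\,d\eta .
$$
We have $|\hat v(\eta)|^2=O(h(1+h^{1/2}|\eta-re/h|)^{-n})$. Integrating this in $r$ gives $O(h^{3/2}(1+h^{1/2}|\eta\cdot e^\perp|)^{2-n})$. The part $|\eta\cdot e^\perp|>\mu/4$ is negligible. In the rest, the integral of $\chi_1(|\eta|)$ along a line parallel to $e$ is $O(1/\delta)$, and the transverse integral is $O(h^{-1/2})$. So the integral over $r$ and $\eta$ is $O(h/\delta)$. Summing over unit intervals of $\mu'$, the set $\mathcal B$ contributes $O(T\,|\mathcal B|\,h^{-2}\cdot h/\delta)=O(\mu/T)$.

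\emph{Points $(y,e)\notin\mathcal B$.} Adding the negligible terms with $\hat\psi(\mu+\mu_j)$, we get
$$
\sum_j\big(\hat\psi(\mu-\mu_j)+\hat\psi(\mu+\mu_j)\big)|\langle e_j,v\rangle|^2=2\int\psi(t)e^{-it\mu}\,\langle\cos(t\sqrt{-\Delta})v,v\rangle\,dt .
$$
By Lemma \ref{lem_beams} in Appendix \ref{app_beams}, the inner product is at most $h^3$ in absolute value on the support of $\psi$. So these points contribute $O(Th)$.
\end{proof}

\begin{center}\textbf{Proof of Theorem \ref{thm_weyl}}\end{center}

\begin{proof}
We use the Tauberian argument of \cite{DG}. Let $T=(\log\log\log\mu)^c$, with $c$ so small that Lemma \ref{lem_trace} applies at all frequencies in $[\mu/2,2\mu]$. Put $\rho_T(\nu)=T\rho(T\nu)$.

For $\mu'\in[\mu/2,2\mu]$ we have
$$
\sum_jT\chi(T(\mu'-\mu_j))=\frac1{2\pi}\sum_j\int e^{-it(\mu'-\mu_j)}\hat\chi(t/T)\,dt .
$$
Split $\hat\chi(t/T)$ using $1=\hat\rho(t)+(1-\hat\rho(t))$. The first part is $O(\mu)$ by \eqref{eq_cluster}, and the second is $O(\mu/T)$ by Lemma \ref{lem_trace}. So each interval of length $1/T$ in $[\mu/2,2\mu]$ contains $O(\mu/T)$ of the $\mu_j$. It follows that
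$$
N_1(\mu)-(N_1*\rho_T)(\mu)=O(\mu/T).
$$
Next,
$$
(N_1*\rho_T-N_1*\rho)(\mu)=\sum_j\int e^{it(\mu-\mu_j)}\,\frac{\hat\rho(t/T)-\hat\rho(t)}{2\pi it}\,dt ,
$$
which is $O(\mu/T)$ by Lemma \ref{lem_trace}. Together with \eqref{eq_short}, this gives $\mathcal E(\mu^2)=O(\mu/T)$.
\end{proof}

\appendix

\section{Recovering a Derivative from Higher Differences}\label{app_differences}

Here we prove Lemma \ref{lem_differences}.

\begin{proof}
Let $\rho_0=|I|/(100n)$. We may assume that $\delta^{1/2}\le\rho_0$, since otherwise $g^+=0$ works. Let $G'$ be the set of $s\in G$ such that
$$
|[s-\rho,s+\rho]\setminus G|\le\rho/(100n^3)\quad\text{for all }\rho\le3n\rho_0 .
$$
By the Hardy--Littlewood maximal inequality, $|I\setminus G'|\le|I|/4$ if $c_0$ is small.

\emph{Polynomial approximation at one scale.} Fix $s\in G'$ and $\delta^{1/2}\le\rho\le\rho_0$, and let $I_\rho=[s-\rho,s+\rho]$. We write $\approx$ for equality up to $M^C\rho^2$. Let $c_i=(-1)^{i+1}\binom ni$, and put
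$$
T(y,h)=\sum_{i=1}^nc_i\,g(y+ih).
$$
Call $h\in[0,\rho]$ \emph{good} for $y$ if $y+jh\in G$ for $j=1,\dots,n$. By the density condition, for any $n+1$ points of $[s-2n\rho,s+2n\rho]$, more than half of all $h$ are good for all of them. If $y\in G$ and $h$ is good for $y$, then $g(y)\approx T(y,h)$ by hypothesis.

Let $y\in I_\rho$, and let $h$ be good for $y$. Let $h''$ be good for all the points $y+ih$, $0\le i\le n$. Applying the hypothesis to the rows and the columns of the array $y+ih+jh''$, we get
$$
T(y,h)\approx\sum_{i,j=1}^nc_ic_j\,g(y+ih+jh'')\approx T(y,h'').
$$
One $h''$ serves for two given values of $h$. So $T(y,h)\approx\tilde g(y)$, where $\tilde g(y)$ is the average of $T(y,h)$ over all good $h$. The function $\tilde g$ is continuous on $I_\rho$, and $\tilde g\approx g$ on $G\cap I_\rho$.

Now let $y,y+a,\dots,y+na$ be any progression in $I_\rho$, and choose $h$ good for all of its points. Then
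$$
\Delta_a^n\tilde g(y)\approx\sum_{j=1}^nc_j\,\Delta_a^ng(y+jh)\approx0 .
$$
By Whitney's theorem, a continuous function on an interval is within $6\sup|\Delta_a^n\tilde g|$ of a polynomial of degree less than $n$; the constant is from \cite{Sendov}. So there is such a polynomial $P_\rho$ with $g\approx P_\rho$ on $G\cap I_\rho$.

\emph{Comparing scales.} Let $\rho$ run through the numbers $2^{-\nu}\rho_0\ge\delta^{1/2}$; there are at most $M$ of them. The set $G$ fills half of $I_{\rho/2}$. So by the inequalities of Remez and Markov, the Taylor coefficients of degree $d$ of $P_\rho$ and $P_{\rho/2}$ at $s$ differ by at most $M^C\rho^{2-d}$. In the same way, the coefficients of $P_{\rho_0}$ are at most $M^C\rho_0^{-d}$.

Let $g^*(s)$ be the linear coefficient at the smallest scale. Summing over scales, $|g^*(s)|\le M^C$, and the linear coefficient of $P_\rho$ is within $M^C\rho$ of $g^*(s)$. For $d\ge2$, the coefficient of degree $d$ is at most $M^C\rho^{2-d}$. Taking $\rho$ comparable to $|s'-s|+\delta^{1/2}$, we obtain
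\begin{equation}\label{eq_taylor}
|g(s')-g(s)-g^*(s)(s'-s)|\le M^C\big((s'-s)^2+\delta\big)\qquad(s\in G',\ s'\in G).
\end{equation}
For $|s'-s|>\rho_0$ this is trivial.

Let $G''$ be a maximal $\delta^{1/2}$-separated subset of $G'$. Adding \eqref{eq_taylor} for the pairs $(s,s')$ and $(s',s)$ shows that $g^*$ is $M^C$-Lipschitz on $G''$. Extend it from $G''$ to a bounded Lipschitz function $g^+$ on $\R$ with the same constants. Each point of $G'$ is within $\delta^{1/2}$ of $G''$, so \eqref{eq_taylor} gives the conclusion.
\end{proof}

\section{Gaussian Beams over Long Times}\label{app_beams}

We keep the notation of the proof of Lemma \ref{lem_trace}.

\begin{lemma}\label{lem_beams}
Let $(y,e)\notin\mathcal B$, $1/2\le r\le3/2$, and $v=v_{y,re}$. If $1/h\ge\exp\exp\exp(T^C)$, then
$$
|\langle\cos(t\sqrt{-\Delta})v,v\rangle|\le h^3\quad\text{for }t_1\le|t|\le T.
$$
\end{lemma}

\begin{proof}
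We use Gaussian beams \cite{Ralston}, and only need to follow the constants. Along a straight piece $x(t)$ of a trajectory, a beam has the form
$$
h^{-1/2}e^{iS/h}\sum_{j\le n}h^jA_j ,
$$
where $S$ and the $A_j$ are polynomials in $x-x(t)$. They satisfy the eikonal equation $\del_tS=\mp|\nabla S|$ and the transport equations to a high order along $x(t)$. This order, the degrees and $n$ are absolute constants. At $t=0$ we take one beam of each sign, so that their sum has Cauchy data $(v,0)$ up to a high power of $h$. They follow the trajectories $\Phi^{\pm t}(y,e)$.

Call a beam \emph{$\Lambda$-bounded} at a given time if its coefficients are at most $\Lambda$, and the Hessian $M$ of $S$ satisfies $\operatorname{Im}M\ge1/\Lambda$. The initial beams are $C$-bounded.

During a free flight, $M(t)=M(0)U(t)^{-1}$ with $U(t)=I\pm t\,\Pi M(0)/r$, where $\Pi$ is the projection orthogonal to the ray. Since $\operatorname{Im}(U^*M(0))=\operatorname{Im}M(0)$, we have
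$$
\|U^{-1}\|\le C\Lambda^2,\qquad\operatorname{Im}M(t)=(U^{-1})^*\operatorname{Im}M(0)\,U^{-1}.
$$
The other coefficients solve a triangular system of linear differential equations. Its homogeneous parts are solved by substituting $U(t)^{-1}(x-x(t))$ into a polynomial and, for the amplitudes, multiplying by $(\det U)^{-1/2}$. So a free flight replaces $\Lambda$ by at most $(T\Lambda)^C$.

At a reflection, the outgoing phase is the other solution of the eikonal equation that agrees with the incoming phase on $\R\times\del\Omega$, to the fixed order. The outgoing amplitudes are then determined by the boundary condition. This uses a fixed number of derivatives of $\del\Omega$, and the only division is by the normal derivative of the phase, which is at least $T^{-8}/2$. The imaginary parts of the two Hessians agree on the tangent plane of $\R\times\del\Omega$, which is transverse to both rays. So a reflection also replaces $\Lambda$ by at most $(T\Lambda)^C$.

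There are at most $T^C$ reflections, so all beams are $\Lambda$-bounded with $\Lambda=\exp\exp(T^C)$. Extend each beam slightly past the ends of its chord, and cut it off to a tube of radius $\Lambda^{-C}$. As the trajectory avoids $\mathcal G_{T^{-8}}$, these tubes meet $\del\Omega$ only near the points of reflection, and the cutoff errors are exponentially small in $\Lambda^{-C}/h$. The sum of the beams satisfies the wave equation, the boundary condition and the initial conditions up to errors $\Lambda^Ch^{10}$ in $C^3$. Subtract an extension of the boundary error and apply the energy inequality. This shows that the sum is within $\Lambda^Ch^{10}$ of $\cos(t\sqrt{-\Delta})v$ in $L^2$ for $|t|\le T$.

Finally let $t_1\le|t|\le T$. Then $\Phi^{\pm t}(y,e)$ is at distance at least $\eps=\eps_{T^4}$ from $(y,e)$. If the positions differ by at least $\eps\Lambda^{-C}$, then the inner product of the beam with $v$ is exponentially small in $\eps^2\Lambda^{-C}/h$. Otherwise the directions differ by at least $\eps/2$, and each integration by parts gains a factor $h^{1/2}(\Lambda/\eps)^C$. Since $h\le(\eps/\Lambda)^{C}$ for as large a $C$ as we need, the lemma follows.
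\end{proof}

\section*{Potential Applications and Further Areas of Study}

Theorem \ref{thm_weyl} shows that in every smooth planar domain, both the multiplicity of $\lambda_j$ and the gap $\lambda_{j+1}-\lambda_j$ are $O(\lambda_j^{1/2}(\log\log\log\lambda_j)^{-c})$.

We do not expect the triple logarithm to be optimal. It comes from quantifier elimination and from the choice of scale in Section \ref{sec_gain}. It would be interesting to know whether a power of $\log\lambda$ can be gained in every domain, and whether the bound in Theorem \ref{thm_order} can be made polynomial in $q$.

Our method does not apply as it stands in higher dimensions. There two mirrors can be conjugate in some directions and not in others, so Sections \ref{sec_isolate} and \ref{sec_gain} would need new arguments.

\end{document}
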